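\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Sgn}{\operatorname{Sgn}}

\title[Maximal regularity for nonlinear gradient flows]{Weighted maximal regularity for nonlinear gradient flows on the half-line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Brezis, the gradient flow of a convex functional on a Hilbert space has $L^2$-maximal regularity. We show that it has $L^p$-maximal regularity for every $p\in(1,\infty)$, and that the gradient flow of a nonlinear Dirichlet form has $L^p(L^q)$-maximal regularity for all $p,q\in(1,\infty)$. The estimates hold with one-sided Sawyer weights and in rearrangement invariant norms, with constants independent of the functional. In particular, for the parabolic $m$-Laplace equation on an arbitrary open set, the time derivative lies in $L^q$ whenever the right-hand side does. The proof rests on a one-sided Coifman inequality for nonlinear accretive operators.
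\end{abstract}

\maketitle

\section{Motivation and outline of the main result}

An evolution equation $\dot u+Au=f$ has maximal regularity in a function space if both terms on the left belong to that space as soon as their sum does. For linear $A$ the map $f\mapsto Au$ is a singular integral operator, and this allows one to change the exponents of integrability. For degenerate nonlinear diffusion there is no kernel, and the basic estimate is tied to the exponent $2$. The purpose of this article is to remove that restriction.

\medskip

We first fix the setting. All spaces are real, and $\R_+=[0,\infty)$. Let $H$ be a Hilbert space, and let $\varphi:H\to[0,\infty]$ be convex and lower semicontinuous with $\varphi(0)=0$. By Brezis \cite[Chapter III]{Br73}, for every $f\in L^2_{loc}(\R_+;H)$ the problem
\begin{equation}\label{flow}
 \dot u+\partial\varphi(u)\ni f \text{ on } \R_+,\qquad u(0)=0,
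\end{equation}
has a unique solution $u\in W^{1,2}_{loc}(\R_+;H)$, and
\begin{equation}\label{energy}
 \varphi(u(\tau))=\int_0^\tau\langle f-\dot u,\dot u\rangle\ud t\qquad(\tau>0).
\end{equation}
Hence $\|\dot u\|_{L^2(0,\tau;H)}\le\|f\|_{L^2(0,\tau;H)}$. If $v$ is the solution for another right-hand side $k$, then, with $X=H$,
\begin{equation}\label{contraction}
 |u(t)-v(t)|_X\le\int_0^t|f-k|_X\ud s .
\end{equation}

For scalar diffusion equations one has $H=L^2(\Omega,\mu)$ with a $\sigma$-finite measure $\mu$, and the energy satisfies
\begin{equation}\label{dirichlet}
 \varphi\big(u-\beta(u-v)\big)+\varphi\big(v+\beta(u-v)\big)\le\varphi(u)+\varphi(v)\qquad(u,v\in H)
\end{equation}
for every odd, nondecreasing, $1$-Lipschitz function $\beta:\R\to\R$. We then call $\varphi$ a \emph{Dirichlet form}; see B\'enilan \& Picard \cite{BP79}, B\'enilan \& Crandall \cite{BC91} and Cipriani \& Grillo \cite{CG03}. Since only odd $\beta$ are required, the flow need not preserve order. Throughout, we are in one of two cases:
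\begin{itemize}
\item[(H)] $\varphi$ is arbitrary, $X=H$, and we put $q=2$;
\item[(D)] $\varphi$ is a Dirichlet form and $X=L^q(\Omega,\mu)$ with $q\in(1,\infty)$.
\end{itemize}

For quadratic $\varphi$, the estimate
\begin{equation}\label{question}
 \|\dot u\|_{L^p(\R_+;X)}\le C\,\|f\|_{L^p(\R_+;X)}\qquad(1<p<\infty)
\end{equation}
is contained in the theorem of de Simon \cite{dS64} in case (H), and in that of Lamberton \cite{La87} in case (D). A quantitative version of the latter was recently given by Egert, Giesselmann \& Hoffmann \cite{EGH26}. Chill \& Kr\'ol \cite{CK18} showed that linear maximal regularity extrapolates to weighted rearrangement invariant spaces, for weights satisfying the one-sided condition of Sawyer \cite{Sa86} on the half-line. Their argument exploits causality: the solution operator obeys a Coifman inequality in terms of the backward maximal function
\[
 M^-f(t):=\sup_{0\le s<t}\frac1{t-s}\int_s^t|f(r)|_X\ud r .
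\]
For the sharp dependence on the weight in the linear one-sided theory, see Lerner \cite{Le26}.

The nonlinear results known to us are of a different kind. Arendt \& Hauer \cite{AH20} extend the $L^2$-estimate to perturbed flows, and Cianchi \& Maz'ya \cite{CM20} obtain second order $L^2$-regularity for the parabolic $m$-Laplace equation. The bounds on $\dot u$ which follow from accretivity or homogeneity \cite{BC81} need regularity of $f$ in time. The Calder\'on-Zygmund theory of Acerbi \& Mingione \cite{AM07} concerns the spatial gradient. As far as we know, the validity of \eqref{question} for $(p,q)\neq(2,2)$ has been open even for the $m$-Laplacian.

\medskip

Our main result, Theorem \ref{main}, gives \eqref{question} in both cases and for all exponents. It is derived from the Coifman inequality
\[
 \int_{\R_+}|\dot u|_X^p\,w\ud t\le C\int_{\R_+}(M^-f)^p\,w\ud t\qquad\big(1\le p<\infty,\ w\in A^-_\infty(\R_+)\big),
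\]
in which $C$ depends only on $p$, $q$ and $w$. Proposition \ref{endpoints} adds endpoint estimates.

The plan of proving a one-sided Coifman inequality and combining it with the weighted theory of $M^-$ is taken from \cite{CK18}. In the nonlinear problem, one-sidedness also provides the substitute for the kernel. We show in Section \ref{sec.coifman} that a feedback of size at most $\lambda$ can track the solution at every time at which $M^-f\le\lambda$. This reduces the Coifman inequality to a stability property under small, bounded forces. In Section \ref{sec.stability} we verify that property for gradient flows by means of two obstacle problems. Obstacle problems were used in place of the Calder\'on-Zygmund decomposition, for the Riesz transforms, by Ouyang, Spector \& Stockdale \cite{OSS26}, and Lemma \ref{parabolic} is a nonlinear parabolic counterpart of their decomposition. Section \ref{sec.main} contains the main result, and Section \ref{sec.apply} the applications.

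\section{The one-sided Coifman inequality for accretive operators}\label{sec.coifman}

A \emph{weight} is a measurable function $w:\R_+\to\R_+$ which is positive almost everywhere. We write $w(S)=\int_Sw\ud t$, and $w(a,b)$ if $S=(a,b)$. Following \cite[Definition 2.1]{CK18}, we have $w\in A_p^-(\R_+)$, $p\in(1,\infty)$, if
\[
 \sup_{0\le a<b<c}\frac{w(b,c)}{(c-a)^p}\Big(\int_a^bw^{1-p'}\ud t\Big)^{p-1}<\infty .
\]
We have $w\in A^-_\infty(\R_+)$ if, for some $C,\delta>0$, the inequality $|S|/(c-a)\le C(w(S)/w(b,c))^\delta$ holds for all $0\le a<b<c$ and all measurable $S\subseteq[a,b]$. Such weights are locally integrable on $(0,\infty)$, and $A_p^-(\R_+)\subseteq A_\infty^-(\R_+)$ by H\"older's inequality.

Let $\E$ be a rearrangement invariant Banach function space on $\R_+$ with Boyd indices $p_\E\le q_\E$, normalised so that both equal $p$ for $\E=L^p$. The space $\E_w$ has the norm $\|g^*_w\|_\E$, where $g_w^*$ is the decreasing rearrangement of $g$ with respect to $w\ud t$. It has the Fatou property. We write $\E_w(X)$ for its $X$-valued version. We use two facts from \cite{CK18}.
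\begin{itemize}
\item[(W1)] If $w\in A^-_\infty(\R_+)$, then there are $C_w,\kappa>0$ such that
\[
 w(S)\le C_w\Big(\frac{|S|}{b-a}\Big)^\kappa w(a,c)
\]
for all $0\le a<b<c$ and all measurable $S\subseteq(b,c)$. This is \cite[Proposition 3.3]{CK18}, after reflection.
\item[(W2)] If $p_\E,q_\E\in(1,\infty)$ and $w\in A^-_{p_\E}(\R_+)$, then $M^-$ is bounded on $\E_w$, and $\E_w$ embeds continuously into $L^r_{loc}(\R_+)$ for some $r>1$; see \cite[Proposition 4.1 and Lemma 4.2]{CK18}.
\end{itemize}

In this section $X$ may be any Banach space. Let $A:X\to X$ be Lipschitz continuous with $A0=0$, and \emph{accretive}, that is,
\[
 |x-x'+h(Ax-Ax')|_X\ge|x-x'|_X\qquad(x,x'\in X,\ h>0).
\]
By a \emph{solution on $[a,b]$ with right-hand side $f\in L^\infty(a,b;X)$} we mean a function $u\in W^{1,\infty}(a,b;X)$ with $\dot u+Au=f$. No constant below depends on the Lipschitz constant of $A$.

\begin{definition}
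Let $K>0$ and $\gamma:(0,1)\to(0,\infty)$. We say that $A$ satisfies the \emph{stability condition} $(S_{K,\gamma})$ if
\[
 |\{t\in(a,b):|Au(t)|_X>K\lambda\}|\le\delta\,(b-a)
\]
whenever $\lambda>0$, $\delta\in(0,1)$, and $u$ is a solution on $[a,b]$ with $|Au(a)|_X\le\lambda$ and $|f|_X\le\gamma(\delta)\lambda$ almost everywhere.
\end{definition}

\begin{theorem}\label{coifman}
Assume $(S_{K,\gamma})$. Let $f\in L^\infty(\R_+;X)$ have compact support in $(0,\infty)$, and let $u$ be the solution on $\R_+$ with $u(0)=0$. If $w\in A^-_\infty(\R_+)$ and $q_\E<\infty$, then
\[
 \|Au\|_{\E_w(X)}\le C(K,\gamma,w,\E)\,\|M^-f\|_{\E_w}.
\]
Moreover, $\lambda\,|\{|Au|_X>\lambda\}|\le C(K,\gamma)\,\|f\|_{L^1(\R_+;X)}$ for every $\lambda>0$.
\end{theorem}

We prepare the proof with two lemmas. The first uses the sign feedback familiar from control theory, and it replaces the regularity conditions on a kernel.

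\begin{lemma}\label{tracking}
Let $u$ and $f$ be as in Theorem \ref{coifman}, let $[a,b]\subseteq\R_+$, and let $\lambda,\varepsilon>0$. There is a solution $v$ on $[a,b]$ with $v(a)=u(a)$, whose right-hand side is bounded by $\lambda$, such that
\[
 |u(t)-v(t)|_X\le\varepsilon\quad\text{for every } t\in(a,b]\text{ with } M^-f(t)\le\lambda .
\]
\end{lemma}

\begin{proof}
The map $Rx:=\lambda x/\max(|x|_X,\varepsilon)$ is Lipschitz continuous and bounded by $\lambda$. Let $v$ solve
\[
 \dot v+Av=R(u-v),\qquad v(a)=u(a),
\]
and put $e:=u-v$. At almost every $t$ with $|e(t)|_X>\varepsilon$ we have, as $h\downarrow0$,
\[
 e(t-h)=\Big(1+\frac{h\lambda}{|e(t)|_X}\Big)e(t)+h\big(Au(t)-Av(t)\big)-hf(t)+o(h).
\]
By accretivity, the sum of the first two terms has norm at least $|e(t)|_X+h\lambda$. Therefore
\[
 \frac{\mathrm d}{\mathrm dt}|e|_X\le|f|_X-\lambda\quad\text{almost everywhere on }\{|e|_X>\varepsilon\}.
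\]
Suppose that $|e(t)|_X>\varepsilon$, and let $s\in(a,t)$ be the last time before $t$ with $|e(s)|_X=\varepsilon$. Then $\int_s^t(|f|_X-\lambda)\ud r>0$, so that $M^-f(t)>\lambda$.
\end{proof}

The second lemma is a good $\lambda$ inequality. The geometric subdivision in its proof is standard for one-sided weights; compare Mart\'in-Reyes \& de la Torre \cite{MT94}.

\begin{lemma}\label{goodlambda}
Under the assumptions of Theorem \ref{coifman}, let $\tau>0$ and $G:=|Au|_X\chi_{(0,\tau)}$. For every $\eta>0$ there is $\gamma_0>0$, depending only on $\eta$, $\gamma$ and $w$, such that
\[
 w(\{G>(K+1)\lambda\})\le\eta\,w(\{G>\lambda\})+w(\{M^-f>\gamma_0\lambda\})\qquad(\lambda>0).
\]
\end{lemma}

\begin{proof}
Choose $\delta\in(0,1)$ with $2C_w(4\delta)^\kappa\le\eta$, and put $\gamma_0:=\gamma(\delta)$. The function $|Au|_X$ is continuous and vanishes near $0$. So $\{G>\lambda\}$ is a disjoint union of intervals $(a,b)$ with $a>0$ and $|Au(a)|_X=\lambda$. Fix one of them, and let
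\[
 S:=\{t\in(a,b):G(t)>(K+1)\lambda,\ M^-f(t)\le\gamma_0\lambda\}.
\]
It suffices to show that $w(S)\le\eta\,w(a,b)$.

Apply Lemma \ref{tracking} at the level $\gamma_0\lambda$, with $\varepsilon$ so small that $\varepsilon\operatorname{Lip}(A)\le\lambda$. The resulting solution $v$ satisfies $|Av(a)|_X=\lambda$, and $|Av|_X>K\lambda$ on $S$. The stability condition for $v$ on $[a,c]$ yields
\[
 |S\cap(a,c)|\le\delta\,(c-a)\qquad(a<c\le b).
\]
Let $t_j:=a+2^{-j}(b-a)$ and $S_j:=S\cap(t_{j+1},t_j)$ for $j\ge0$. Then $|S_j|\le4\delta(t_{j+1}-t_{j+2})$, and (W1) gives $w(S_j)\le C_w(4\delta)^\kappa w(t_{j+2},t_j)$. Each point lies in at most two of the intervals $(t_{j+2},t_j)$, so summation over $j$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{coifman}]
Let $s>0$. If $\lambda$ exceeds both $G^*_w(\frac s{2\eta})$ and $\gamma_0^{-1}(M^-f)^*_w(\frac s2)$, then the right-hand side in Lemma \ref{goodlambda} is at most $s$. Hence
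\[
 G_w^*(s)\le(K+1)\Big(G_w^*\big(\tfrac s{2\eta}\big)+\gamma_0^{-1}(M^-f)^*_w\big(\tfrac s2\big)\Big).
\]
Since $q_\E<\infty$, the norm of the dilation $g\mapsto g(\frac{\cdot}{2\eta})$ on $\E$ tends to $0$ with $\eta$. We fix $\eta$ so that this norm is at most $1/(2K+2)$. The function $G$ is bounded with compact support in $(0,\infty)$, so $\|G\|_{\E_w}$ is finite and can be absorbed. This gives $\|G\|_{\E_w}\le C\|M^-f\|_{\E_w}$, and we let $\tau\to\infty$.

For the second assertion take $w=1$ and $\eta=1/(2K+2)$. By Lemma \ref{goodlambda} and the weak type $(1,1)$ of $M^-$, the finite number $N:=\sup_\lambda\lambda|\{G>\lambda\}|$ satisfies $N\le N/2+(K+1)\gamma_0^{-1}\|f\|_{L^1(\R_+;X)}$.
\end{proof}

\section{The stability condition for gradient flows}\label{sec.stability}

We return to the cases (H) and (D), and write $|\cdot|_r$ for the norm of $L^r(\Omega,\mu)$. Let $\mathcal B$ be the set of odd, nondecreasing Lipschitz functions on $\R$. For $e,d\in L^2(\Omega)$ and $h>0$ we have the implication
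\begin{equation}\label{qaccretive}
 \langle d,\beta(e)\rangle\ge0\text{ for all }\beta\in\mathcal B\quad\Longrightarrow\quad|e|_q\le|e+hd|_q .
\end{equation}
Indeed, the Moreau envelopes $j_\varepsilon$ of $s\mapsto|s|^q$ increase to this function as $\varepsilon\downarrow0$, and $j_\varepsilon'\in\mathcal B$. It remains to integrate $j_\varepsilon(e+hd)\ge j_\varepsilon(e)+hd\,j_\varepsilon'(e)$.

\begin{definition}
An operator $A:H\to H$ is a \emph{regular gradient} if it is Lipschitz continuous and strongly monotone, and $A=\nabla\psi$ for a convex function $\psi\ge0$ with $\psi(0)=0$. In case (D) we require in addition that, for some $L$ and all $u,v\in H$, $\beta\in\mathcal B$,
\begin{equation}\label{regular}
 \langle Au-Av,\beta(u-v)\rangle\ge0\quad\text{and}\quad|Au-Av|_q\le L\,|u-v|_q .
\end{equation}
\end{definition}

A regular gradient acts as a Lipschitz map on $V:=H\cap X$. By density and \eqref{qaccretive}, it extends from $V$ to an accretive Lipschitz map on $X$, again denoted by $A$.

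\begin{theorem}\label{stability}
There are constants $K_q$ and $C_{q,\varepsilon}$ $(\varepsilon>0)$ with the following property. If $A$ is a regular gradient, $u$ is a solution on $[a,b]$ with right-hand side $f$, and $y:=Au(a)$, then
\begin{equation}\label{local}
 \int_a^b\big(|Au|_X-K_q|y|_X\big)_+^q\ud t\le\varepsilon\,(b-a)\,|y|_X^q+C_{q,\varepsilon}\int_a^b|f|_X^q\ud t .
\end{equation}
In particular, $A$ satisfies $(S_{K,\gamma})$ with $K$ and $\gamma$ depending only on $q$.
\end{theorem}

The proof needs three lemmas, in which $A=\nabla\psi$ is a regular gradient. The first is a version of Kato's inequality; for linear operators compare Brezis \& Strauss \cite{BS73}. We denote by $\Sgn$ the subdifferential of the absolute value on $\R$.

\begin{lemma}\label{kato}
Assume {\rm(D)}. Let $\Gamma$ be an odd, maximal monotone graph in $\R\times\R$, and let $u,v,z\in H$ satisfy $z\in\Gamma(u-v)$ almost everywhere. Then $\langle Au-Av,z\rangle\ge0$.
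\end{lemma}

\begin{proof}
The Yosida approximation $\Gamma_\varepsilon$ belongs to $\mathcal B$, and $z=\Gamma_\varepsilon(u+\varepsilon z-v)$. By \eqref{regular}, $\langle A(u+\varepsilon z)-Av,z\rangle\ge0$. Now let $\varepsilon\to0$.
\end{proof}

Next we split $Au(t)$ into a part which is no larger than its initial value and a part which is controlled by the force. In case (D), size is measured by
\[
 \Lambda_\lambda(g):=\int_\Omega(|g|-\lambda)_+\ud\mu\le\frac{|g|_2^2}{4\lambda}\qquad(\lambda>0).
\]

\begin{lemma}\label{elliptic}
Let $u\in W^{1,2}(a,b;H)$, $f:=\dot u+Au$ and $y:=Au(a)$.
\begin{itemize}
\item[(i)] There are $z,d\in C([a,b];H)$ with $Au=z+d$, $|z(t)|_H\le|y|_H$ for all $t$, and
\begin{equation}\label{dest}
 \int_a^b|d|_H^2\ud t\le\int_a^b\langle f,d\rangle\ud t .
\end{equation}
\item[(ii)] In case {\rm(D)}, for every $\lambda>0$ there are $z,d\in C([a,b];H)$ with $Au=z+d$ such that \eqref{dest} holds and, for all $t$,
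\[
 \Lambda_\lambda(z(t))\le\Lambda_\lambda(y),\qquad|d(t)|_1\le2\Lambda_\lambda(Au(t)).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathcal C:=\{z\in H:|z|_H\le|y|_H\}$ in (i), and $\mathcal C:=\{z\in H:\Lambda_\lambda(z)\le\Lambda_\lambda(y)\}$ in (ii). This set is closed and convex, and it contains $y$. The conjugate $\psi^*$ is strongly convex and continuously differentiable, with $\nabla\psi^*=A^{-1}$. Therefore
\[
 \psi_{\mathcal C}(x):=\max_{z\in\mathcal C}\big(\langle z,x\rangle-\psi^*(z)\big)\qquad(x\in H)
\]
has a Lipschitz continuous gradient, and $\nabla\psi_{\mathcal C}(x)$ is the unique maximiser. Moreover $\psi_{\mathcal C}(x)\le\psi(x)$, with equality if $Ax\in\mathcal C$.

Put $z:=\nabla\psi_{\mathcal C}(u)$ and $d:=Au-z$. Since $\psi-\psi_{\mathcal C}$ vanishes at $u(a)$,
\[
 0\le(\psi-\psi_{\mathcal C})(u(b))=\int_a^b\langle d,\dot u\rangle\ud t=\int_a^b\big(\langle d,f\rangle-|d|_H^2-\langle d,z\rangle\big)\ud t .
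\]
So \eqref{dest} follows once we know that $\langle d,z\rangle\ge0$. We fix $t$, omit it from the notation, and put $v:=A^{-1}z$ and $e:=u-v$. Then $d=Au-Av$, and the optimality of $z$ means that $e$ lies in the normal cone of $\mathcal C$ at $z$.

(i) If $y=0$, then $z=0$, and if $e=0$, then $d=0$. Otherwise $e$ is a positive multiple of $z$, and $\langle d,z\rangle\ge0$ by monotonicity.

(ii) We claim that $e\in\Gamma(z)$ almost everywhere, for an odd, maximal monotone graph $\Gamma$ which vanishes on $(-\lambda,\lambda)$. If $\Lambda_\lambda(y)=0$, then $\mathcal C$ consists of the functions bounded by $\lambda$, and we take for $\Gamma$ the subdifferential of the indicator function of $[-\lambda,\lambda]$. If $\Lambda_\lambda(y)>0$, then the continuous convex constraint defining $\mathcal C$ is strictly satisfied at $0$. Hence $e\in\nu\,\partial\Lambda_\lambda(z)$ for some $\nu\ge0$, and we take the subdifferential of $s\mapsto\nu(|s|-\lambda)_+$. Lemma \ref{kato}, applied to $\Gamma^{-1}$, now gives $\langle d,z\rangle\ge0$.

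It remains to estimate $|d|_1$. On $U:=\{e\ne0\}$ we have $z\sgn e\ge\lambda$. Thus $\mu(U)<\infty$, and $d\sgn e\le|Au|-\lambda$ on $U$. Let $U'\subseteq\Omega\setminus U$ have finite measure. The function $\chi_U\sgn e-\chi_{U'}\sgn d$ belongs to $H$ and is a selection of $\Sgn(e)$. By Lemma \ref{kato},
\[
 \int_{U'}|d|\ud\mu\le\int_Ud\sgn e\ud\mu .
\]
Exhausting $\Omega\setminus U$, we obtain
\[
 |d|_1\le\int_U(|d|+d\sgn e)\ud\mu=2\int_U(d\sgn e)_+\ud\mu\le2\Lambda_\lambda(Au).\qedhere
\]
\end{proof}

For $q<2$ we also need an analogue of Lemma \ref{tracking} in which the feedback acts at each point of $\Omega$ separately.

\begin{lemma}\label{parabolic}
Assume {\rm(D)}. Let $u\in W^{1,2}(a,b;H)$, $f:=\dot u+Au$ and $\lambda>0$. There is $v\in W^{1,2}(a,b;H)$ with $v(a)=u(a)$ such that $k:=\dot v+Av$ has the following properties on $Q:=(a,b)\times\Omega$:
\[
 |k|\le\lambda\text{ a.e.},\qquad\dot u=\dot v\text{ a.e. on }\{|k|<\lambda\},\qquad\int_Qk^2\le\int_Qkf .
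\]
\end{lemma}

\begin{proof}
The functional $\vartheta:=\lambda|\cdot|_1$ is convex and lower semicontinuous on $H$. Consider the problem
\[
 \dot e+\partial\vartheta(e)\ni f-Au+A(u-e),\qquad e(a)=0 .
\]
The right-hand side is Lipschitz continuous in $e$. By Brezis' theorem for $\vartheta$, by \eqref{contraction} with $X=H$, and by Picard iteration, there is a solution $e\in W^{1,2}(a,b;H)$. Put $v:=u-e$. Then
\[
 k=f-Au+Av-\dot e\in\partial\vartheta(e),
\]
which means that $k\in\lambda\Sgn(e)$ almost everywhere. In particular, $|k|\le\lambda$, and $e=0$ where $|k|<\lambda$. By Fubini's theorem, $e(\cdot,\omega)$ is a primitive of $\dot e(\cdot,\omega)$ for almost every $\omega$. Hence $\dot e=0$ almost everywhere on $\{e=0\}$. Finally, \eqref{energy} for $\vartheta$ and Lemma \ref{kato} give
\[
 0\le\vartheta(e(b))=\int_a^b\langle k,f-k-(Au-Av)\rangle\ud t\le\int_Q(kf-k^2).\qedhere
\]
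\end{proof}

\begin{proof}[Proof of Theorem \ref{stability}]
The last assertion follows from \eqref{local} and Chebyshev's inequality, with $K:=K_q+1$ and $\gamma(\delta)^q:=\delta/(2C_{q,\delta/2})$. By density and continuous dependence on the data, it suffices to prove \eqref{local} for $u(a)\in V$ and $f\in L^\infty(a,b;V)$. Then $u\in W^{1,\infty}(a,b;V)$, the lemmas apply, and $Au$ is bounded in $X$.

\emph{The case $q=2$.} This includes case (H). By Lemma \ref{elliptic}(i), $(|Au|_H-|y|_H)_+\le|d|_H$ and $\int_a^b|d|_H^2\ud t\le\int_a^b|f|_H^2\ud t$.

\emph{An estimate at a fixed level.} Assume (D), let $\lambda>0$ and $\rho\ge0$, and take $z,d$ from Lemma \ref{elliptic}(ii). With $F:=(|f|-\rho\lambda)_+$ we have
\[
 \langle f,d\rangle\le\rho\lambda|d|_1+\tfrac12|F|_2^2+\tfrac12|d|_2^2 .
\]
So \eqref{dest} and the bound for $|d|_1$ imply
\[
 \int_a^b|d|_2^2\ud t\le\int_a^b\big(4\rho\lambda\,\Lambda_\lambda(Au)+|F|_2^2\big)\ud t .
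\]
On the other hand, $\Lambda_{2\lambda}(Au)\le\Lambda_\lambda(z)+\Lambda_\lambda(d)\le\Lambda_\lambda(y)+|d|_2^2/(4\lambda)$. Consequently,
\begin{equation}\label{level}
\begin{split}
 \int_a^b\big(\Lambda_{2\lambda}(Au)&-\Lambda_\lambda(y)\big)_+\ud t\\
 &\le\rho\int_a^b\Lambda_\lambda(Au)\ud t+\frac1{4\lambda}\int_Q(|f|-\rho\lambda)_+^2 .
\end{split}
\end{equation}
Below we use the identity
\[
 q(q-1)\int_0^\infty\lambda^{q-2}\Lambda_\lambda(g)\ud\lambda=|g|_q^q,
\]
and the inequality $(s-s')_+^q\le(s^q-(s')^q)_+$ for $s,s'\ge0$.

\emph{The case $q>2$.} Let $\rho>0$. We multiply \eqref{level} by $q(q-1)\lambda^{q-2}$ and integrate over $\lambda$. Since the positive part of an integral is at most the integral of the positive part,
\[
 P:=\int_a^b\big(2^{1-q}|Au|_q^q-|y|_q^q\big)_+\ud t\le\rho\int_a^b|Au|_q^q\ud t+\frac{\rho^{2-q}}{2(q-2)}\int_Q|f|^q .
\]
Here $P<\infty$ and $\int_a^b|Au|_q^q\ud t\le2^{q-1}(P+(b-a)|y|_q^q)$. For $\rho\le2^{-q}$ we deduce
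\[
 P\le2^q\rho\,(b-a)|y|_q^q+\frac{\rho^{2-q}}{q-2}\int_Q|f|^q .
\]
With $K_q:=2$, the left-hand side of \eqref{local} is at most $2^{q-1}P$. It remains to choose $\rho$ small.

\emph{The case $q<2$.} For $\lambda>0$ take $v$ and $k$ from Lemma \ref{parabolic}. We have $kf\le(k^2+f^2)/2$ and $kf\le\lambda|f|$, and therefore
\[
 \int_Qk^2\le2\int_Q\min(f^2,\lambda|f|).
\]
At almost every point where $|\dot u|>4\lambda$, either $|k|=\lambda$ or $|Av|=|k-\dot u|>3\lambda$. Thus, for almost every $t$,
\[
 \mu(\{|\dot u(t)|>4\lambda\})\le\lambda^{-2}|k(t)|_2^2+\lambda^{-1}\Lambda_{2\lambda}(Av(t)).
\]
We apply \eqref{level} with $\rho=0$ to $v$, noting that $Av(a)=y$, and find
\[
 \int_a^b\Big(\mu(\{|\dot u(t)|>4\lambda\})-\frac{\Lambda_\lambda(y)}\lambda\Big)_+\ud t\le\frac5{2\lambda^2}\int_Q\min(f^2,\lambda|f|).
\]
Multiplication by $q\lambda^{q-1}$ and integration over $\lambda$ yield
\[
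 \int_a^b\Big(4^{-q}|\dot u|_q^q-\frac{|y|_q^q}{q-1}\Big)_+\ud t\le\frac{5q}2\Big(\frac1{q-1}+\frac1{2-q}\Big)\int_Q|f|^q .
\]
Since $|Au|_q\le|\dot u|_q+|f|_q$, this gives \eqref{local} with $K_q:=4(q-1)^{-1/q}$.
\end{proof}

\section{Maximal regularity in rearrangement invariant spaces}\label{sec.main}

We now pass from regular gradients to an arbitrary $\varphi$. Let $J_n:=(I+\frac1n\partial\varphi)^{-1}$, let $B_n:=n(I-J_n)$ be the Yosida approximation, and put $A_n:=B_n+\frac1nI$. Recall from \cite[Chapter II]{Br73} that $B_n$ is monotone and Lipschitz continuous, that $B_nx\in\partial\varphi(J_nx)$, and that $A_n$ is the gradient of the convex function
\[
 \psi_n(x):=\varphi(J_nx)+\tfrac n2|x-J_nx|_H^2+\tfrac1{2n}|x|_H^2 .
\]

\begin{lemma}\label{approx}
Each $A_n$ is a regular gradient. If $f_n\to f$ in $L^2(0,\tau;H)$, then the solutions of $\dot u_n+A_nu_n=f_n$, $u_n(0)=0$, converge in $W^{1,2}(0,\tau;H)$ to the solution $u$ of \eqref{flow}.
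\end{lemma}

\begin{proof}
For the first assertion, only \eqref{regular} needs an argument. Let $g\in\partial\varphi(x)$ and $g'\in\partial\varphi(x')$. Estimating the left-hand side of \eqref{dirichlet} from below by the subgradient inequalities, we get $\langle g-g',\beta(x-x')\rangle\ge0$. By scaling, this holds for every $\beta\in\mathcal B$. Now let $x,x'\in H$ be arbitrary, and put $e:=J_nx-J_nx'$ and $d:=B_nx-B_nx'$. Then $x-x'=e+d/n$, and since $\beta$ is nondecreasing,
\[
 \langle d,\beta(x-x')\rangle\ge\langle d,\beta(e)\rangle\ge0 .
\]
By \eqref{qaccretive}, $|e|_q\le|x-x'|_q$, so that $|d|_q\le2n|x-x'|_q$. Both properties survive the addition of $\frac1nI$.

The convergence is classical, and we recall the proof. The identity \eqref{energy} for $\psi_n$ shows that $\dot u_n$, $u_n$ and $B_nu_n$ are bounded in $L^2(0,\tau;H)$, and that $\psi_n(u_n(\tau))$ is bounded. With $g:=f-\dot u$, the monotonicity of $\partial\varphi$ gives
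\[
 \tfrac12\tfrac{\mathrm d}{\mathrm dt}|u_n-u|_H^2\le\langle f_n-f-\tfrac1nu_n,u_n-u\rangle-\tfrac1n\langle B_nu_n-g,B_nu_n\rangle .
\]
Hence $u_n\to u$ uniformly, and $\dot u_n\to\dot u$ weakly in $L^2(0,\tau;H)$. Furthermore $J_nu_n(\tau)\to u(\tau)$, so that $\liminf\psi_n(u_n(\tau))\ge\varphi(u(\tau))$. Comparing \eqref{energy} for $u_n$ and for $u$, we obtain $\limsup\|\dot u_n\|_{L^2}\le\|\dot u\|_{L^2}$. So the convergence is strong.
\end{proof}

The operators $A_n$ are accretive on $X$, and $|\cdot|_X$ is lower semicontinuous on $H$. By Lemma \ref{approx}, the estimate \eqref{contraction} therefore also holds in case (D), for $f,k\in L^2_{loc}(\R_+;H)\cap L^1_{loc}(\R_+;X)$. Thus $f\mapsto u$ extends by continuity to a map from $L^1_{loc}(\R_+;X)$ into $C(\R_+;X)$. Its values are the \emph{mild solutions} of \eqref{flow}.

\begin{theorem}\label{main}
Assume {\rm(H)} or {\rm(D)}, and let $\E$ be a rearrangement invariant Banach function space with $q_\E<\infty$.
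\begin{itemize}
\item[(i)] If $w\in A^-_\infty(\R_+)$ and $f\in L^2_{loc}(\R_+;H)\cap L^1_{loc}(\R_+;X)$, then the solution of \eqref{flow} satisfies
\[
 \|\dot u\|_{\E_w(X)}\le C\,\|M^-f\|_{\E_w}.
\]
\item[(ii)] If $p_\E>1$, $w\in A^-_{p_\E}(\R_+)$ and $f\in\E_w(X)$, then the mild solution of \eqref{flow} belongs to $W^{1,1}_{loc}(\R_+;X)$, and
\[
 \|\dot u\|_{\E_w(X)}\le C\,\|f\|_{\E_w(X)}.
\]
\end{itemize}
The constants depend only on $q$, $\E$ and $w$. In particular, \eqref{question} holds for every $p\in(1,\infty)$, with $C=C(p,q)$.
\end{theorem}

\begin{proof}
(i) Let $f_n(t):=f(t)$ if $1/n\le t\le n$ and $|f(t)|_H+|f(t)|_X\le n$, and $f_n(t):=0$ otherwise. Let $u_n$ be as in Lemma \ref{approx}. It takes values in $V$, so it is also a solution in the sense of Section \ref{sec.coifman}. By Theorems \ref{stability} and \ref{coifman},
\[
 \|A_nu_n\|_{\E_w(X)}\le C(q,\E,w)\,\|M^-f\|_{\E_w}.
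\]
Since $|f_n|_X\le M^-f$ almost everywhere, a bound of the same form holds for $\dot u_n$. Along a subsequence, $\dot u_n(t)\to\dot u(t)$ in $H$ for almost every $t$, and then $|\dot u(t)|_X\le\liminf|\dot u_n(t)|_X$. The Fatou property gives the claim.

(ii) By (W2), $f\in L^r_{loc}(\R_+;X)$ for some $r\in(1,\infty)$. By truncation we find $f_n\in L^2_{loc}(\R_+;H)$ with $|f_n|_X\le|f|_X$ and $f_n\to f$ in $L^1_{loc}(\R_+;X)$. The corresponding solutions $v_n$ of \eqref{flow} converge to $u$ in $X$, locally uniformly. By (i) and (W2),
\[
 \|\dot v_n\|_{\E_w(X)}\le C\|f\|_{\E_w(X)},
\]
and $(\dot v_n)$ is bounded in the reflexive space $L^r(0,\tau;X)$ for every $\tau$. Hence $u\in W^{1,r}(0,\tau;X)$. By Mazur's lemma, suitable convex combinations of the $\dot v_n$ converge to $\dot u$ almost everywhere on $(0,\tau)$. We apply the Fatou property again and let $\tau\to\infty$.
\end{proof}

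\begin{remark}
(a) By causality, the estimates restrict to bounded time intervals. They also cover initial values $u(0)=x$ in the domain of $\partial\varphi$. Indeed, for $y\in\partial\varphi(x)$ the functional $\varphi(x+\cdot)-\varphi(x)-\langle y,\cdot\rangle$ satisfies our assumptions, and the estimates hold with $f-y$ in place of $f$. For the same reason, the normalisation $\varphi\ge\varphi(0)=0$ is immaterial.

(b) For $\E=L^p$, the class of weights in (ii) cannot be enlarged. Suppose that the estimate holds with one constant for all $\varphi$. Given $0\le a<b<c$, take $H=\R$, $\varphi(x)=x^2/(2(c-a))$ and $f=\min(w^{1-p'},n)\chi_{(a,b)}$. Then $f-\dot u\ge\frac1{3(c-a)}\int_a^bf\ud t$ on $(b,c)$, and $f^pw\le f$. It follows that $w(b,c)(\int_a^bf\ud t)^{p-1}\le C(c-a)^p$. Letting $n\to\infty$, we see that $w\in A_p^-(\R_+)$.
\end{remark}

Already for the heat equation, \eqref{question} fails if $p=q=1$ or $p=q=\infty$. The following substitutes hold.

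\begin{proposition}\label{endpoints}
Let $f\in L^2(\R_+;H)$, let $u$ solve \eqref{flow}, and let $\lambda>0$. Then
\[
 \lambda\,|\{t:|\dot u(t)|_X>\lambda\}|\le C_q\,\|f\|_{L^1(\R_+;X)} .
\]
If $\varphi$ is a Dirichlet form, then moreover
\begin{align*}
 \lambda\,(\mathrm dt\otimes\mu)(\{|\dot u|>\lambda\})&\le2\,\|f\|_{L^1(\R_+\times\Omega)},\\
 \int_{\R_+\times\Omega}(|f-\dot u|-\lambda)_+^2&\le\exp(-\lambda)\int_{\R_+\times\Omega}f^2\qquad\text{if }|f|\le1\text{ a.e.}
\end{align*}
\end{proposition}

\begin{proof}
As in the proof of Theorem \ref{main}(i), it suffices to treat a regular gradient $A$, a truncated $f$ and a bounded interval $(0,\tau)$. The first inequality then follows from the second assertion of Theorem \ref{coifman}.

For the second, take $v$ and $k$ from Lemma \ref{parabolic}. By \eqref{energy}, $\int_Q\dot v^2\le\int_Qk^2\le\lambda\int_Q|f|$. Up to a null set, $\{|\dot u|>\lambda\}\subseteq\{|k|=\lambda\}\cup\{|\dot v|>\lambda\}$, and Chebyshev's inequality applies.

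For the third, let $\Phi(\lambda):=\int_Q(|Au|-\lambda)_+^2$. In Lemma \ref{elliptic}(ii) we have $y=0$, so $|z|\le\lambda$. Therefore
\[
 \Phi(\lambda)\le\int_Qd^2\le\int_Q|d|\le2\int_Q(|Au|-\lambda)_+=-\Phi'(\lambda)\qquad(\lambda>0).
\]
Finally, $\Phi(0)\le\int_Qf^2$ by Lemma \ref{elliptic}(i).
\end{proof}

\section{Application to nonlinear diffusion}\label{sec.apply}

In this section $p_\E,q_\E\in(1,\infty)$ and $w\in A^-_{p_\E}(\R_+)$. Note that \eqref{dirichlet} passes from a convex functional to its lower semicontinuous envelope, because $e\mapsto\beta(e)$ is continuous on $L^2(\Omega)$.

\subsection{Equations in divergence form}

Let $\Omega\subseteq\R^N$ be open. Let $F:\Omega\times\R^N\to[0,\infty)$ be measurable in the first variable and convex in the second, with $F(x,0)=0$. Let $\mathcal D$ consist either of the compactly supported Lipschitz functions on $\Omega$, or of all locally Lipschitz functions in $L^2(\Omega)$. Define $\varphi$ as the lower semicontinuous envelope on $L^2(\Omega)$ of the functional which equals $\int_\Omega F(x,\nabla u)\ud x$ on $\mathcal D$ and $\infty$ elsewhere. Then \eqref{flow} is the variational formulation of
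\begin{equation}\label{pde}
 \partial_tu-\operatorname{div}\partial_\xi F(x,\nabla u)\ni f,\qquad u(0)=0,
\end{equation}
with Dirichlet or Neumann boundary conditions, respectively.

\begin{theorem}\label{thm.pde}
For every $q\in(1,\infty)$ and every $f\in\E_w(L^q(\Omega))$, the mild solution of \eqref{pde} satisfies
\[
 \|\partial_tu\|_{\E_w(L^q(\Omega))}\le C(q,\E,w)\,\|f\|_{\E_w(L^q(\Omega))}.
\]
\end{theorem}

\begin{proof}
Let $u,v\in\mathcal D$, and let $\beta$ be as in \eqref{dirichlet}. Then $\beta(u-v)\in\mathcal D$, and its gradient is $\theta\,\nabla(u-v)$ with a measurable $\theta:\Omega\to[0,1]$. The two functions on the left of \eqref{dirichlet} thus have the gradients $(1-\theta)\nabla u+\theta\nabla v$ and $\theta\nabla u+(1-\theta)\nabla v$. By the convexity of $F$, the functional $\varphi$ is a Dirichlet form, and Theorem \ref{main} applies.
\end{proof}

No growth, smoothness or strict convexity of $F$ is needed. The choice $F=|\xi|$ gives the total variation flow. The choice $F=|\xi|^m/m$ gives the operator $\Delta_mu=\operatorname{div}(|\nabla u|^{m-2}\nabla u)$, for which we record the unweighted statement.

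\begin{corollary}
Let $m,p,q\in(1,\infty)$ and $f\in L^2((0,\tau)\times\Omega)$. Let $u$ solve $\partial_tu-\Delta_mu=f$ with $u(0)=0$ and homogeneous Dirichlet or Neumann conditions. Then
\[
 \|\partial_tu\|_{L^p(0,\tau;L^q)}+\|\Delta_mu\|_{L^p(0,\tau;L^q)}\le C(p,q)\,\|f\|_{L^p(0,\tau;L^q)},
\]
where the constant is independent of $m$, $N$, $\Omega$ and $\tau$.
\end{corollary}

\subsection{Nonlocal equations}

The conclusion of Theorem \ref{thm.pde} also holds for the flow of
\[
 \varphi(u)=\int_\Omega\int_\Omega F\big(x,x',u(x)-u(x')\big)\ud\mu(x)\ud\mu(x'),
\]
where $F\ge0$ is finite, measurable and convex in its last variable, with $F(x,x',0)=0$. Lower semicontinuity follows from Fatou's lemma. For $e=u-v$ we have $\beta(e(x))-\beta(e(x'))=\theta(x,x')(e(x)-e(x'))$ with $0\le\theta\le1$, and \eqref{dirichlet} follows by convexity as before. This covers the fractional $m$-Laplacian and $m$-Laplacians on weighted graphs.

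\subsection{The porous medium equation}

Let $\Omega\subseteq\R^N$ be a bounded smooth domain and $m\ge1$. By Brezis \cite{Br71}, the equation $\partial_tu-\Delta(|u|^{m-1}u)=f$ with homogeneous Dirichlet conditions is the gradient flow of $\frac1{m+1}\int_\Omega|u|^{m+1}\ud x$ in $H=H^{-1}(\Omega)$. Case (H) of Theorem \ref{main} therefore gives, for $u(0)=0$ and $f\in L^2_{loc}(\R_+;H^{-1})$,
\[
 \|\partial_tu\|_{\E_w(H^{-1})}+\big\|\nabla(|u|^{m-1}u)\big\|_{\E_w(L^2)}\le C(\E,w)\,\|f\|_{\E_w(H^{-1})}.
\]

\end{document}
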